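# The space complexity of streaming pattern matching and periodicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that streaming pattern matching with $k$ mismatches, with the mismatches reported, has space complexity $\Theta(k\log^2 m/\log k)$ bits. Here $m$ is the pattern length, the text length $n$ is polynomial in $m$, and $\log^2 n\le k\le m^{1-\varepsilon}$. Both bounds are new. We also compute all periods up to $n/2$ of a stream with $k$ wildcards or mismatches in one pass and $O(k\log^2 n)$ bits, which settles the dependence on $k$. Finally, we prove that exact streaming pattern matching with inverse-polynomial error needs $\Omega(\log^{3/2}m)$ bits, so a constant number of fingerprints cannot suffice.

## 1. Introduction

Strings are indexed from 0, substrings $X[a,b)$ are half-open, and logarithms are binary. A text $T$ of length $n$ arrives one symbol at a time. *Time $t$* is the moment when $T[0,t)$ has been read.

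- A position $c$ is an *$h$-occurrence* of $Q$ if $\mathrm{Ham}(T[c,c+|Q|),Q)\le h$.
- An integer $p$ is an *$h$-period* of $X$ if $X[i]\ne X[i+p]$ for at most $h$ indices $0\le i<|X|-p$.
- A *wildcard-period* is an integer that becomes a $0$-period under some assignment of letters to the wildcards.
- The *mismatch list* of two strings of equal length gives each position where they differ, with both symbols.

In the *streaming $k$-mismatch problem* [RS17, CKP19], a pattern $P$ of length $m$ is preprocessed and then taken away. At each time $c+m$, the algorithm must say whether $c$ is a $k$-occurrence of $P$ and, if so, output the mismatch list. Everything retained about $P$ counts as space. Exact matching is the case $k=0$.

### Previous results

For this summary, let $n=m^{O(1)}$.

**Mismatches.** A sequence of papers [PP09, CFPSS16, RS17, GKP18] led to the $O(k\log m\log(m/k))$-bit algorithm of Clifford, Kociumaka and Porat [CKP19]. The known lower bound is the size of one answer, $\Omega(k\log(m/k)+k\log|\Sigma|)$ bits for alphabet $\Sigma$.

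**Periods.** Finding periods above $n/2$ in one pass needs linear space [EJS10]. For $k$ wildcards, Ergün, Grigorescu, Sadeqi Azer and Zhou [EGSZ18] find the periods $p<n/2$ in $O(k^3\log^9 n)$ bits, provided the last $p$ symbols contain no wildcard. They prove an $\Omega(k\log n)$ lower bound for $2<k=o(\sqrt n)$. The same lower bound holds for mismatches [EGSZ17]. The best upper bound, for mismatches or wildcards, is $O(k^2\log^3 n)$ bits, by El Ghazi and Starikovskaya [ES25].

**Exact matching.** The algorithms of Porat and Porat [PP09] and Breslauer and Galil [BG14] use $O(\log^2 m)$ bits. To our knowledge, no lower bound above $\Omega(\log m)$ was known. Clifford, Jalsenius, Porat and Sach [CJPS13] raised this gap as an open problem.

### New results

Our lower bounds allow arbitrary preprocessing, unlimited computation and free access to a random string $R$. Our algorithms know $n$ and $k$, work over alphabets of size $n^{O(1)}$, and run in polynomial time. All their answers are correct with probability $1-n^{-\gamma}$, for any fixed $\gamma$.

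**Theorem 1 (mismatches).**

(a) Fix $\varepsilon>0$ and let $1\le k\le m^{1-\varepsilon}$. The streaming $k$-mismatch problem requires
$$\Omega\!\left(\frac{k\log^2 m}{\log(k\log m)}\right)$$
bits. This holds for binary strings with $n=2m$, even if each answer need only be correct with probability $2/3$.

(b) For $\log^2 n\le k\le m$, the problem can be solved in $O(k\log n\log m/\log k)$ bits.

Thus the complexity is $\Theta(k\log^2m/\log k)$ when $2m\le n\le m^{O(1)}$ and $\log^2n\le k\le m^{1-\varepsilon}$. For smaller $k$, including $k=1$, part (a) shows that [CKP19] is optimal up to a factor $O(\log\log m)$.

**Theorem 2 (periods).** Let $k\ge1$. One pass and $O(k\log^2 n)$ bits suffice to output all $k$-periods $p\le n/2$ of $T$, with their mismatch lists. The same bound holds for all wildcard-periods $p\le n/2$ of a string with at most $k$ wildcards in arbitrary positions.

**Theorem 3 (exact matching).** Let $2^{-\sqrt m}\le\delta\le1/16$. Exact streaming pattern matching with error at most $\delta$ per answer requires $\Omega(\sqrt{\log m}\,\log(1/\delta))$ bits, even for binary strings with $n=2m$. For $\delta=1/m$ this is $\Omega(\log^{3/2}m)$.

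**Limitations.** Theorem 1(a) uses the requirement to report mismatch positions. Theorem 1(b) preprocesses the pattern offline, whereas [CKP19] also streams the pattern. We do not match the running times of earlier algorithms. Gaps of $\log n$ for periods and $\sqrt{\log m}$ for exact matching remain.

## 2. The lower bound for mismatches

The hard text ends with many nested prefixes of the pattern. We corrupt each prefix at a place that the algorithm cannot check. The algorithm must remember the latest corruption. We show that it cannot make room by forgetting the earlier ones.

Suppose the algorithm has $s$-bit states. Its initial state is a function of $(R,P)$. Each transition and answer is a function of $R$, the time, the state and the new symbol.

Put $w=\lfloor\sqrt{km}\rfloor$ and $\Lambda=\log\binom wk=\Omega(k\log m)$. Take the pattern $0^m$ and a text $e\,0^{m-w}$, where $e\in\{0,1\}^w$ is a random vector of weight $k$. The state after $e$ determines $e$ with probability $2/3$, so Fano's inequality gives
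$$s\ge\tfrac23\Lambda-1.\tag{1}$$

### The construction

Let $B=s^3$ and $L=\lfloor\log(m/w)/\log(B+1)\rfloor$. For $1\le i\le L$, choose independently and uniformly:

- blocks $x_{i,1},\dots,x_{i,B}\in\{0,1\}^w$;
- an index $j_i\in\{1,\dots,B\}$;
- a vector $e_i\in\{0,1\}^w$ of weight $k$.

Let $P_0$ be empty and
$$P_i=P_{i-1}\,x_{i,1}\,P_{i-1}\,x_{i,2}\cdots P_{i-1}\,x_{i,B}\,P_{i-1}.$$
Then $|P_L|=w((B+1)^L-1)<m$. The pattern $P$ is $P_L$ padded with zeros.

Let $Q_i$ be the prefix of $P_i$ that ends with the block $x_{i,j_i}$. By induction, $Q_iQ_{i-1}\cdots Q_1$ is a prefix of $P_i$, and hence of $P$. Let $\widetilde Q_i$ be $Q_i$ with its last block replaced by $x_{i,j_i}\oplus e_i$. For $0\le i\le L$, let $V_i$ be the state after the text
$$T_i=\widetilde Q_L\cdots\widetilde Q_{i+1}\,Q_i\cdots Q_1 .$$
Let $C$ consist of $R$, all blocks $x_{i,j}$ and all indices $j_i$.

**Claim.** For $1\le i\le L$, we have $H(V_{i-1}\mid C)\ge H(V_i\mid C)+\frac23\Lambda-5$.

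The claim and (1) give $s\ge\max(1,L)(\frac23\Lambda-5)$. We may assume $s\le k\log^2m$, in which case $\max(1,L)=\Omega(\log m/\log(k\log m))$. So the claim implies Theorem 1(a).

### Proof of the claim

The texts $T_i$ and $T_{i-1}$ agree up to the last block of $Q_i$. Let $U$ be the state just before that block. Given $C$, the state $V_i$ is a function of $U$, and $V_{i-1}$ is a function of $(U,e_i)$. Also, $e_i$ is independent of $(U,C)$. Therefore
$$\begin{aligned}H(V_{i-1}\mid C)&=H(U,e_i\mid C)-H(U,e_i\mid V_{i-1},C)\\&\ge H(V_i\mid C)+\Lambda-H(e_i\mid V_{i-1},C)-H(U\mid V_{i-1},e_i,C).\end{aligned}\tag{2}$$
We bound the last two terms.

**The new corruption is remembered.** The text $T_{i-1}$ ends with $\widetilde Q_iQ_{i-1}\cdots Q_1$, which is a proper prefix of $P$ with $k$ bits flipped. Given $(V_{i-1},C)$, feed the algorithm the rest of $P$. Its answer reveals $e_i$ with probability at least $2/3$. By Fano's inequality,
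$$H(e_i\mid V_{i-1},C)\le1+\Lambda/3.\tag{3}$$

**The old state is remembered.** Consider an auxiliary run on $\widetilde Q_L\cdots\widetilde Q_{i+1}P_i$. Let $U_j$ be its state just before $x_{i,j}$ in this final $P_i$, and let $U_{B+1}$ be its last state. This run does not depend on $j_i$, and $U=U_{j_i}$.

Let $Z$ consist of $R$, the blocks of levels below $i$, and the indices other than $j_i$. Put $a_j=H(U_j\mid Z,x_{i,<j})$. Since $U_{j+1}$ is a function of $(U_j,Z,x_{i,j})$,
$$a_j-a_{j+1}=I(U_j;x_{i,j}\mid Z,x_{i,<j})+H(U_j\mid U_{j+1},Z,x_{i,\le j}).$$
The left sides sum to at most $s$. Write $\xi=x_{i,j_i}$ and $\Gamma=(Z,j_i,x_{i,<j_i})$. Averaging over $j_i$ gives
$$I(U;\xi\mid\Gamma)+H(U\mid U_{j_i+1},\Gamma,\xi)\le s/B=s^{-2}.\tag{4}$$

Let $v(U,\Gamma,y)$ be the state reached from $U$ by reading $y\,Q_{i-1}\cdots Q_1$. Then
$$V_i=v(U,\Gamma,\xi),\qquad V_{i-1}=v(U,\Gamma,\xi\oplus e_i).$$
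Because $Q_{i-1}\cdots Q_1$ is a prefix of $P_{i-1}$, the pair $(V_i,\Gamma)$ determines $U_{j_i+1}$. So (4) gives $H(U\mid V_i,\Gamma,\xi)\le s^{-2}$. Guessing the most likely value errs with probability at most the conditional entropy. Hence there is a function $\psi$ for which the event
$$\psi\big(v(U,\Gamma,y),\Gamma,y\big)\ne U\tag{5}$$
has probability at most $s^{-2}$ when $y=\xi$.

The block $\xi$ is uniform given $\Gamma$. By (4) and Pinsker's inequality, $(U,\Gamma,\xi)$ is within total variation distance $1/s$ of $(U,\Gamma,\xi^*)$, where $\xi^*$ is a fresh uniform block. Adding $e_i$ to $\xi^*$ does not change the latter distribution. So $(U,\Gamma,\xi)$ and $(U,\Gamma,\xi\oplus e_i)$ are within distance $2/s$.

Thus (5) has probability at most $3/s$ when $y=\xi\oplus e_i$. Since $U$ has $s$ bits, Fano's inequality gives $H(U\mid V_{i-1},e_i,C)\le4$. Substituting this and (3) into (2) proves the claim. ∎

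**Remark.** The proof also gives $\Omega(\log^2m/\log\log m)$ bits for *exact* matching if each occurrence must be reported with the $\lceil\log m\rceil$ text bits before it. Take $w=\Lambda=\lceil\log m\rceil$ and $e_i$ uniform in $\{0,1\}^w$. To obtain (3), complete $Q_{i-1}\cdots Q_1$ to an occurrence.

## 3. The lower bound for exact matching

We prove Theorem 3 by a small-error form of round elimination, in the spirit of the greater-than lower bound of [MNSW98].

Put $\lambda=\log(1/\delta)$, $w=\lceil\sqrt m\rceil$, $r=\lfloor\sqrt{\log(m/w)}\rfloor$ and $L=r^2$. For a sequence $x$ of $w$-bit blocks, let $Z_0(x)$ be empty and
$$Z_i(x)=Z_{i-1}(x)\,x_i\,Z_{i-1}(x).$$
Choose $x=(x_1,\dots,x_L)$ uniformly. The pattern $P(x)$ is $Z_L(x)$, which has length less than $m$, padded with zeros. Let $A$ be the $s$-bit state after preprocessing.

By the chain rule, some $h\in\{r,2r,\dots,r^2\}$ satisfies
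$$I(A;x_{(h-r,h]}\mid R,x_{\le h-r})\le s/r.\tag{6}$$
For $y=(y_1,\dots,y_h)$, let $V(y)$ be the state reached from $A$ on the text $Z_h(y)$. By the chain rule again, some $i\in(h-r,h]$ satisfies
$$I(V(x_{\le h});x_i\mid R,A,x_{<i})\le s/r.\tag{7}$$

**A test on $(R,x,y)$.** Starting from $V(y)$, feed the algorithm $P(x)$ with its prefix $Z_i(x)$ removed. Accept if it reports an occurrence at the end. The outcome depends only on $(R,x,V(y))$. Since $Z_h(y)$ ends with $Z_i(y)$, there is an occurrence exactly when $y_{\le i}=x_{\le i}$.

Let $\mu_j$ be the law of $(R,x,y)$ when $y_{\le j}=x_{\le j}$ and the other blocks of $y$ are fresh and uniform. Under these laws the input is independent of $R$. Hence
$$\mu_i(\text{reject})\le\delta,\qquad\mu_{i-1}(\text{accept})\le\delta+2^{-w}\le2\delta.$$

**Two texts that reach the same state.** Using fresh randomness, draw $y$ from the conditional law of $x_{\le h}$ given $(R,A,x_{\le i})$. Then draw $y'$ from the conditional law of $y$ given $(R,A,y_{<i},V(y))$. Both $(R,A,y)$ and $(R,A,y')$ have the law of $(R,A,x_{\le h})$. Moreover,
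$$y_{\le i}=x_{\le i},\qquad y'_{<i}=x_{<i},\qquad V(y')=V(y).$$

Let $\nu$ and $\nu'$ be the laws of $(R,x,y)$ and $(R,x,y')$. By (6), the relative entropy of $\nu$ satisfies
$$D(\nu\|\mu_i)=(h-i)w-H(y\mid R,x)=I(A;x_{(i,h]}\mid R,x_{\le i})\le s/r.$$
With $G=(R,A,x_{<i})$, we similarly have
$$D(\nu'\|\mu_{i-1})=\big[(h-i+1)w-H(y'\mid G)\big]+I(y';x\mid G).$$
The bracket equals $I(A;x_{[i,h]}\mid R,x_{<i})\le s/r$. Given $G$, the sequence $x\to x_i\to V(y)\to y'$ is a Markov chain. So the last term is at most $s/r$ by (7).

For any event $E$, data processing gives $\nu(E)\le(D(\nu\|\mu)+1)/\log(1/\mu(E))$. The test has the same outcome on $y$ and $y'$, so
$$1=\nu(\text{reject})+\nu'(\text{accept})\le\frac{3s/r+2}{\lambda-1}.$$
Thus $s\ge r(\lambda-3)/3$. Since $\lambda\ge4$, Theorem 3 follows. ∎

## 4. Tools for the algorithms

Put $K=40k$. We use the $O(k\log n)$-bit sketch $\mathrm{sk}$ of [CKP19, §2 of the arXiv version]. It supports the following operations in polynomial time and $O(k\log n)$ bits:

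- Compute any one of $\mathrm{sk}(X)$, $\mathrm{sk}(Y)$, $\mathrm{sk}(XY)$ from the other two.
- Given $j$, compute either of $\mathrm{sk}(X)$, $\mathrm{sk}(X^j)$ from the other.
- Update a sketch after a substitution whose position, old symbol and new symbol are known.
- Given sketches of two strings of equal length, output their mismatch list or report that their distance exceeds $K$.

We compare, or take roots of, only strings from a polynomial-size family fixed by the input. By a union bound, we assume that all operations succeed.

Write $F(t)=\mathrm{sk}(T[0,t))$. The algorithms maintain $F(t)$ at time $t$.

**Fact 4.** If $c<c'$ are $h$-occurrences of $Q$, then $c'-c$ is a $2h$-period of $Q$. It is therefore a $4h$-period of every string within distance $h$ of $Q$.

This is the triangle inequality.

**Fact 5.** Suppose we know $F(a)$, $F(a+\pi)$ and the mismatch list of $T[a,b)$ and $T[a+\pi,b+\pi)$. Then $F(t)$ can be computed from $F(t')$ whenever $t,t'\in[a,b+\pi]$ and $t\equiv t'\pmod\pi$.

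Indeed, for $a\le t\le b$, substitutions convert between $\mathrm{sk}(T[a,t))$ and $\mathrm{sk}(T[a+\pi,t+\pi))$.

Call a set $Z$ of positions *coherent* if every positive difference of its elements is a $20k$-period of $T[\min Z,\max Z)$. By Fact 4, the $5k$-occurrences of a string $Q$ that start in a window of length $|Q|$ form a coherent set.

The next lemma adapts the encoding of [CKP19], from which its gcd and majority ideas come.

**Lemma 6 (buffers).** Suppose the elements $t$ of a coherent set $Z$ are inserted in any order, each with $F(t)$. There is an $O(k\log n)$-bit structure that answers a query $t$ with either the correct $F(t)$ or "absent". It never answers "absent" for an inserted position. All operations take polynomial time.

*Proof.* Assume $|Z|\ge2$. Let $W=T[\min Z,\max Z)$ and $N=|W|$, and let $g$ be the gcd of the differences in $Z$. Index $W$ cyclically.

A *$p$-defect* is an index $x$ with $W[x]\ne W[x+p]$. Call $p$ *good* if $g\mid p$ and there are at most $K$ $p$-defects. For $t\in Z$, the shift $p=t-\min Z$ is good, because $p$ and $N-p$ are $20k$-periods of $W$. Hence the good shifts have gcd $g$.

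To *compare* two indices means to learn that their symbols are equal, or else to learn both symbols. Comparisons compose along a path, since the first and last unequal links reveal the end symbols. This gives the following rule.

(†) Suppose $d\mid N$ and we can compare any two indices congruent modulo $d$. If we know the $p$-defects, with their symbols, in one interval of length $d$, then we can compare any two indices congruent modulo $\gcd(d,p)$.

To do so, alternately move within a class modulo $d$ into that interval and step by $p$.

*Representation.* Let $d_0=N$. While $d_j>g$, pick a good $p_j$ not divisible by $d_j$, and put $d_{j+1}=\gcd(d_j,p_j)\le d_j/2$. Let $J=O(\log K)$ be the first index with $d_J=g$ or $d_J\le N/(8K)$.

For each $j<J$, some interval of length $d_j$ has at most $Kd_j/N\le K2^{-j}$ $p_j$-defects. Store $p_j$, that interval and its defects. This stores at most $2K$ defects in total, and by (†) it allows comparisons modulo $d_J$.

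If $d_J>g$, also store the $g$-defects in $[0,d_J)$. We show that there are at most $4K$ of them. A class modulo $d_J$ containing none of the earlier stored defects is constant. So at most $2K$ such classes are nonconstant.

Let $\nu_j(x)$ be the distribution of symbols on the class of $x$ modulo $d_j$. Steps of $p_j$ cycle through the classes modulo $d_j$ inside one class modulo $d_{j+1}$. Each defect met changes the distribution by at most $d_j/N$ in total variation. So $\nu_j(x)$ is within $Kd_j/N$ of $\nu_{j+1}(x)$.

These bounds sum to at most $1/4$ over $j\ge J$. The symbol of a constant class modulo $d_J$ therefore fills at least $3/4$ of its class modulo $g$. Thus $x$ is a $g$-defect only if $x$ or $x+g$ lies in a nonconstant class, which gives the bound $4K$.

We can now compare modulo $g$. The recursion in (†) has depth $O(\log K)$ and makes $O(N^2)$ calls.

*Queries.* Also store $g$, the endpoints of $Z$ and their values of $F$. Suppose $t=\min Z+ig$ lies between the endpoints. Comparing each $x$ with $x\bmod g$ converts $\mathrm{sk}(W)$ into $\mathrm{sk}(W[0,g)^{N/g})$. Take the root, take the $i$th power, and undo the substitutions below $ig$. This gives $\mathrm{sk}(W[0,ig))$, and so $F(t)$. For any other $t$, answer "absent".

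*Insertions.* The first two insertions are trivial. Afterwards, the new position and the two old endpoints split the new string as $W'=XY$. Comparing $\mathrm{sk}(XY)$ with $\mathrm{sk}(YX)$ gives all $|X|$-defects of $W'$, of which there are at most $K$ by coherence.

If the new position is interior, (†) gives comparisons modulo the new gcd. Otherwise suppose $W=X$, the case $W=Y$ being symmetric. We can compare indices of $W'$ at distance $|X|$ or $|Y|$. Steps of $-|X|$ lead into $W$, so the old structure compares any two indices of $W'$ whose difference is divisible by $g$. Alternating such moves with steps of $+|Y|$ from inside $W$ gives comparisons modulo the new gcd, $\gcd(g,|Y|)$.

With these comparisons we count defects, search for good shifts and intervals, and build the new representation. ∎

## 5. Periods in one pass

We prove Theorem 2. Write $d(c,\ell)=\mathrm{Ham}(T[c,c+\ell),T[0,\ell))$. Then $p$ is a $k$-period exactly when $d(p,n-p)\le k$.

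It suffices to have $F(p)$ and $F(n-p)$ available at time $n$ for every $k$-period $p\le n/2$. We then try each $p$ in turn, compare the sketches of $T[0,n-p)$ and $T[p,n)$, and reject $p$ if either value is absent.

### Step 1: keeping $F(p)$

We use prefix doubling, as in [PP09, CKP19]. For each power of two $\ell$, store $F(\ell)$. At time $c+\ell$, insert $c$ into the buffer indexed by $(\ell,\lfloor c/\ell\rfloor)$ if $d(c,\ell)\le2k$. The value $F(c)$ needed for this test comes from level $\ell/2$, or from the previous time step if $\ell=1$. If it is absent, the test fails.

Each buffer holds a coherent set. Discard buffer $(\ell,j)$ at time $(j+3)\ell$, so that $O(\log n)$ buffers exist at once. We obtain the following.

(∗) At time $t$, the value $F(c)$ is available whenever $d(c,t-c)\le2k$. So if $F(\ell)$ is stored, then at time $c+\ell$ we either obtain the mismatch list for $d(c,\ell)$ or learn that $d(c,\ell)>2k$.

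### Step 2: epochs

While reading, we partition $[0,n)$ into *epochs* $[\ell,\ell')$, each with a parameter $u$. The first has $\ell=0$ and $u=1$.

An epoch runs *rounds* starting at times $y=\ell,\ell+u,\ell+2u,\dots$. A round holds $F(y)$ and tests $d(\pi,y)\le2k$ at time $y+\pi$, for $\pi=1,\dots,u$. The epoch ends at the first of two events:

- All $u$ tests of a round have failed. The next epoch has parameter $2u$.
- The time reaches $\lceil(n+\ell)/2\rceil$. The next epoch keeps parameter $u$.

Each epoch doubles $u$ or halves $n-\ell$, so there are $O(\log n)$ epochs. Every epoch satisfies:
$$\text{distinct positions }c\text{ with }d(c,\ell)\le k\text{ are more than }u/2\text{ apart.}\tag{8}$$
This is trivial for $u=1$, and it persists when $\ell$ grows. Suppose $u$ doubles at time $\ell'=y+u$. By Fact 4, two $k$-occurrences of $T[0,\ell')$ at distance $\pi\le u$ would give $d(\pi,y)\le2k$. The failed round excludes this.

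For each epoch, let $y$ now denote the start of its last round with a successful test. Keep one successful $\pi$ from that round, together with $F(\pi)$ and the mismatch list for $d(\pi,y)$. Then $y+\pi\le\ell'$. If no test succeeded, put $y=\ell$. In both cases keep $F(\ell)$, $F(y)$ and $F(\ell')$, and note that $\ell\le y<\ell'\le y+2u$.

### Step 3: keeping $F(n-p)$

Assign $p\le n/2$ to the epoch containing $x=n-2p$, so that $n-p=p+x$. Call $p$ *viable* if $d(p,\ell')\le k$. Since $p\le\lfloor(n-\ell)/2\rfloor$, we have $p+\ell'\le n$. So every $k$-period is viable.

We obtain $F(p+x)$ for each viable $p$ by time $p+\ell'$.

*Case $p<2u$.* At time $p+\ell$, test whether $d(p,\ell)\le k$. By (8), at most four such $p$ pass. Record $F(p+x)$ for each of them when it arrives.

*Case $p\ge2u$.* The epoch has ended by time $p+y$. At that time test whether $d(p,y)\le k$, and if so watch $p$ until time $p+\ell'$. By (8), at most five positions are watched at once.

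If $x\ge y$, record $F(p+x)$ directly. Otherwise choose $x'\in[y,y+\pi)$ with $x'\equiv x\pmod\pi$, and record $F(p+x')$. If $p$ is viable, then at time $p+\ell'$ property (∗) gives $F(p)$ and the mismatch list for $d(p,\ell')$. Apply Fact 5 with shifts $p$, $\pi$ and $p$:
$$F(p+x')\ \longrightarrow\ F(x')\ \longrightarrow\ F(x)\ \longrightarrow\ F(p+x).$$

In both cases, at time $p+\ell'$ we insert $n-p$ into a single buffer for the epoch if $p$ is viable. The inserted set is coherent. Indeed, if $p_0$ is the least viable value, then all inserted positions lie in $[n/2,n-p_0]\subseteq[p_0,p_0+\ell')$. By Fact 4, their differences are $4k$-periods of $T[p_0,p_0+\ell')$.

Each epoch uses $O(k\log n)$ bits, which gives $O(k\log^2n)$ in total.

### Wildcards

Treat the wildcard as an ordinary letter. Every wildcard-period is then a $2k$-period, so compute all $2k$-periods $p\le n/2$ with their mismatch lists.

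A residue class modulo $p$ with no listed mismatch is constant. In any other class, every symbol of the class appears in a listed mismatch. So $p$ is a wildcard-period exactly when the list shows at most one distinct non-wildcard letter in each class. ∎

## 6. The optimal algorithm for mismatches

A *matcher for $Q$* solves the streaming $k$-mismatch problem for the pattern $Q$. Given $\mathrm{sk}(Q)$, the mismatch list of a $k$-occurrence $c$ and the value $F(c)$ determine each other at time $c+|Q|$. So it suffices to make $F(c)$ available then.

Prefix doubling spends $O(k\log n)$ bits each time the length doubles. We spend the same amount each time it grows by a factor of about $k/\log n$. As in [BG14, CFPSS16], we separate periodic and aperiodic prefixes.

### Periodic patterns

**Lemma 7.** Suppose $Q$ has a $2k$-period $\pi$ with $1\le\pi\le|Q|/2$. A matcher for $Q[0,2\pi)$ yields a matcher for $Q$ with $O(k\log n)$ additional bits.

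*Proof.* A *candidate* is a $k$-occurrence $c$ of $Q[0,2\pi)$. At time $c+2\pi$, its mismatch list and stored pattern sketches give $F(c)$ and $F(c+\pi)$.

Call $x$ a *defect* if $T[x]\ne T[x+\pi]$. A candidate $c$ has at most $4k$ defects in $[c,c+\pi)$. A $k$-occurrence of $Q$ has at most $4k$ defects in $[c,c+|Q|-\pi)$.

A *run* is opened by a candidate $a$ and stores $F(a)$ and $F(a+\pi)$. At each time $a+j\pi$ with $j\ge2$, it compares the sketches of the last two blocks of length $\pi$ and records the defects. It is discarded once it has seen more than $8k$ defects. At time $t$, a surviving run has seen all defects in $[a,t-2\pi]$, and only defects below $t-\pi$.

At time $c+2\pi$, after the runs are updated, a new candidate $c$ joins the most recently opened run if that run has seen at most $4k$ defects. Otherwise $c$ opens a new run and joins it.

Let $a$ be the origin of its run and $\bar c=a+((c-a)\bmod\pi)$. Compute $F(\bar c)$ by Fact 5 and insert it into the run's buffer. There are at most $4k$ defects in $[a,c)$, so $\bar c$ is a $5k$-occurrence of $Q[0,\pi)$. All inserted positions lie in $[a,a+\pi)$, so they form a coherent set.

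If $c$ is a $k$-occurrence of $Q$, its run has seen at most $8k$ defects at time $c+|Q|$. We then recover $F(c)$ from $F(\bar c)$ by Fact 5, trying every surviving run.

It remains to count runs. Let their origins be $a_1<a_2<\cdots$. Before time $a_j+3\pi$, run $j$ has seen at most $4k$ defects, so $a_{j+1}\ge a_j+\pi$. The opening of run $j+1$ shows that $[a_j,a_{j+1}+\pi)\subseteq[a_j,a_{j+2})$ has more than $4k$ defects. Hence $[a_j,a_{j+4})$ has more than $8k$, and run $j$ is gone when run $j+4$ opens. Only $O(1)$ runs coexist. ∎

### Aperiodic prefixes

The main idea is as follows. If a candidate starts inside an older partial match, the text around its start approximates a later part of the pattern. If the candidate is a true occurrence, that part will arrive again. We can therefore discard the candidate's sketch and recover it from the second copy.

**Lemma 8.** Let $M=|Q|$ and $u\le\beta\le M\le Bu$. Suppose $Q[0,\beta)$ has no $2k$-period in $[1,u]$. A matcher for $Q[0,\beta)$ yields a matcher for $Q$ with $O(k\log n+B\log^2n)$ additional bits.

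*Proof.* A *candidate* is a $k$-occurrence $c$ of $Q[0,\beta)$. It is *born* at time $c+\beta$, when we learn $F(c)$. Its *age* at time $t$ is $t-c$. It stays *live* until it is killed or has been processed at age $M$. By Fact 4, candidates are more than $u$ apart, so at most $B+1$ are live at once.

**Cheap tests.** The linear sketch of [AMS99], applied to one-hot encodings, uses $O(\log^2n)$ bits and distinguishes Hamming distance at most $k$ from distance above $2k$ with high probability.

Store such a sketch of $Q[\beta,\ell)$ for each $\ell=\beta+u,\beta+2u,\ldots\le M$. Maintain one of $T[c+\beta,t)$ for each live $c$. At each such age $\ell$, compare the two and kill $c$ if the test fails. This takes $O(B\log^2n)$ bits and never kills a $k$-occurrence of $Q$. It also ensures:
$$\text{if }c\text{ is live at time }t,\text{ then }\mathrm{Ham}\big(T[c,t-u),Q[0,t-u-c)\big)\le3k.\tag{9}$$

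**Groups.** Let $\rho(c)$ be the oldest live candidate when $c$ is born, possibly $c$ itself. The function $\rho$ is nondecreasing. Also $\rho(c)\le o$ for every candidate $o$ that is live at or after the birth of $c$.

If $c-\rho(c)\le2\beta$, keep $F(c)$ and call $c$ *settled*. Otherwise, let $a$ be the first member of the most recently opened group. If that group exists and $c-a\le(c-\rho(c))/4$, then $c$ joins it. If not, $c$ opens a new group.

A group with first member $a$ and last member $b$ records $a$, $b$, $p=\rho(b)$, $F(a)$ and $F(b)$. The sketches of its other members are discarded. By construction,
$$b-p>2\beta,\qquad b-a\le(b-p)/4.\tag{10}$$
Since $p$ was live at time $b+\beta$, we have $b-p<M$. By (9), $T[a,b)$ is within distance $3k$ of $Q[a-p,b-p)$.

**Recovery.** For a live member $c$, put $\Delta=c-p$. Record $F$ at its three *probes*
$$a+\Delta,\qquad c+\Delta,\qquad b+\Delta.$$
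By (10), the earliest probe of the group is $2a-p>b+\beta$. A new member can only decrease $2a-p$, and the new value is still in the future. So a group never changes after its first probe.

If $c$ is a $k$-occurrence of $Q$, then $T[a+\Delta,b+\Delta)$ is within distance $k$ of $Q[a-p,b-p)$. It is therefore within distance $4k$ of $T[a,b)$.

At the third probe, compare the sketches of these two text intervals, and kill $c$ if their distance exceeds $4k$. Otherwise the mismatch list converts $\mathrm{sk}(T[a+\Delta,c+\Delta))$ into $\mathrm{sk}(T[a,c))$. This gives $F(c)$, and $c$ becomes settled. It happens at age $b-p<M$, so every $k$-occurrence of $Q$ is settled in time.

**Space.** Fix a time $t$. Let $o$ be the oldest live candidate and $A=t-o$. We bound three kinds of stored data.

*(i) Group records.* Call a group *pending* if it has a live unsettled member. We keep only the pending groups and the most recently opened group. Among groups whose first member is at most $o$, only the last can be pending.

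Let $a_1<a_2<\cdots$ be the first members of the later groups, and put $x_j=a_j-o\le A$. For $j\ge2$, the rule for opening a group gives
$$x_j\le a_j-\rho(a_j)<4(x_j-x_{j-1}).$$
Hence $x_j>\frac43x_{j-1}$, and the record of this group satisfies $a-p<4x_j$. By (10), $b-a\le(a-p)/3$. So its last probe is at
$$2b-p\le a+\tfrac53(a-p)<o+8x_j.$$
If the group is pending, then $A/8<x_j\le A$. Since the $x_j$ grow geometrically, there are $O(1)$ pending groups.

*(ii) Probes of live unsettled candidates.* Fix a pending group and one of the three kinds of probe. Probes of distinct members are more than $u$ apart, so at most one lies in $(t-u,t]$. Store its sketch directly.

The earlier probes lie in $[b,t-u]$. For live members $c<c'$, property (9) shows that $c'-c$ is a $6k$-period of $T[c,t-u)$. Thus $2(c'-c)$ is a $12k$-period of it. Differences of probes have one of these two forms, so these probes are coherent and fit in one buffer.

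*(iii) Live settled candidates.* Each satisfies $c-o\le2(t-c)$. If $c$ was settled at birth, this follows from $c-o\le c-\rho(c)\le2\beta$. If it was settled by probes, it follows from $c-o\le c-p\le t-c$. Hence its age is at least $A/3$.

If $A<6u$, there are only $O(1)$ live candidates. Otherwise, (9) shows that each settled one is a $3k$-occurrence of $Q[0,\lceil A/6\rceil)$. Six windows of length $\lceil A/6\rceil$ cover them, so six buffers suffice.

All needed sketches therefore fit in $O(k\log n)$ bits. Their positions are known explicitly, so at each step we rebuild the buffers from those of the previous step. ∎

### Proof of Theorem 1(b)

Put $B=\lfloor k/\log n\rfloor\ge\lfloor\sqrt k\rfloor$. We build a matcher for a pattern $Q$ of length $M$ recursively. If $M\le k$, store $Q$ and the last $M$ text symbols.

Otherwise put $u=\lceil M/B\rceil$. Let $Q'$ be the longest prefix of $Q$ that has a $2k$-period $\pi\in[1,u]$. Then $|Q'|\ge u$. Recursively build a matcher for the prefix of length $\min(|Q'|,2\pi)\le4M/B$. If that prefix is shorter than $Q'$, Lemma 7 gives a matcher for $Q'$.

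If $Q'=Q$, we are done. Otherwise put $\beta=|Q'|+1$. Holding each answer for one step gives a matcher for $Q[0,\beta)$. By the choice of $Q'$, this prefix has no $2k$-period in $[1,u]$. Lemma 8 gives a matcher for $Q$.

Each level uses $O(k\log n+B\log^2n)=O(k\log n)$ bits. There are $O(\log m/\log k)$ levels, which proves the bound. ∎
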